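\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Sharp super congruences and Bernoulli polynomials]
{Sharp super congruences and Bernoulli polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many super congruences have an error term proportional to $B_{p-2}(a)$, where
$B_n(x)$ is the Bernoulli polynomial of degree $n$ and $a$ is a fixed rational
number. We prove that if the denominator of $a$ is odd and greater than one,
then for each rational number $r$ we have
$$B_{p-2}(a)\not\equiv r\pmod p$$
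for a positive proportion of the primes $p$. The same holds for all even
denominators outside an explicit finite list. In particular, the finite
analogue of $K=\sum_{k\ge1}(\frac k3)/k^2$ is irrational, and the corresponding
$p$-adic $L$-value is a unit for more than one eighth of the primes. We deduce
that an infinite family of super congruences cannot be strengthened.
\end{abstract}

\subjclass[2020]{Primary 11B68; Secondary 11A07, 11B65, 11J72, 11S40}
\maketitle

\section{Introduction}

Let $p>3$ be a prime. Z.-W. Sun \cite{S} discovered that several congruences
modulo $p^2$ for sums of binomial coefficients have a simple next term, which
is a multiple of the Euler number $E_{p-3}$. He called $p$ \emph{exceptional}
when the first of these congruences survives modulo $p^3$, and he found the
examples $149$ and $241$. For another large group of super congruences
\cite[Conjectures 5.6 and 5.12]{S} he predicted a next term proportional to
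$B_{p-2}(1/3)$. Congruences of this group led him to new series for
$$K=\sum_{k=1}^\infty\Big(\frac k3\Big)\frac1{k^2}.$$
Here the Bernoulli polynomials are given by
$te^{xt}/(e^t-1)=\sum_{n\ge0}B_n(x)t^n/n!$.

Other rational arguments occur in the same way. Let $0<a<1$ be rational with
denominator $N\ge3$, and let $p\nmid 6N$. Write $\langle -a\rangle_p$ for the
least nonnegative residue of $-a$ modulo $p$, and put
$$a_p=\frac{a+\langle-a\rangle_p}p .$$
This is again a fraction in $(0,1)$ with denominator $N$. Z.-H. Sun \cite{SZH}
proved that if $2a\not\equiv1\pmod p$, then
\begin{equation}\label{ZH}
\sum_{k=0}^{p-1}\frac{(a)_k(1-a)_k}{k!^2(2k+1)}
\equiv\frac{1-2a_p}{1-2a}-p^2\,\frac{a_p(1-a_p)}{1-2a}B_{p-2}(a)\pmod{p^3},
\end{equation}
where $(a)_k=a(a+1)\cdots(a+k-1)$.

A formula such as \eqref{ZH} identifies the exceptional primes, but it does not
exclude that all large primes are exceptional. In that case the true modulus of
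the super congruence would be higher than the stated one. Questions of this
kind resisted proof for a long time. The infinitude of non-Wieferich primes,
for instance, was known only under hypotheses such as the $abc$ conjecture
\cite{Si}. Very recently Matsusaka \cite{M} showed that at least one of
$B_{p-3}$ and $B_{p-5}$ is nonzero modulo infinitely many $p$. Bachmann
\cite{B} then proved that there are infinitely many non-Wolstenholme primes and
infinitely many non-Wieferich primes, and positive proportions were obtained in
\cite{O} and \cite{Q}. These results concern a few individual constants. We
know of no published result of this type for any of the values $B_{p-2}(a)$.

For $r=b/c$ in lowest terms with $c>0$, set $H(r)=\max\{|b|,c\}$ and
$$\cP(a,r)=\{p\ \text{prime}:\ p\nmid 6N\ \text{and}\
cB_{p-2}(a)\not\equiv b\ (\mathrm{mod}\ p)\}.$$
All densities below are taken relative to the set of primes. Our main theorem
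covers every odd denominator.

\begin{theorem}\label{T1}
Let $a\in(0,1)$ be a rational number whose denominator $N$ is odd. There is a
number $x_0=x_0(a)$ such that
\begin{equation}\label{main}
\prod_{\substack{p\le x\\ p\in\cP(a,r)}}p\ \ge\ \frac{e^{x/(4N)}}{H(r)}
\qquad\text{for all }x\ge x_0\text{ and all }r\in\Q .
\end{equation}
In particular, $\cP(a,r)$ has lower density at least $1/(4N)$ for each
$r\in\Q$. When $N=3$, the lower density is at least $57/440>1/8$, and
\begin{equation}\label{logdens}
\liminf_{x\to\infty}\frac1{\log x}
\sum_{\substack{p\le x\\ p\in\cP(a,r)}}\frac{\log p}p\ \ge\ \frac{57}{200}.
\end{equation}
\end{theorem}

\begin{remark}
The theorem says that $(B_{p-2}(a)\bmod p)_p$ is an irrational element of the
ring $\prod_p\mathbb F_p/\bigoplus_p\mathbb F_p$ (see \cite{KZ} and
\cite{LZ}), and \eqref{main} is a measure of its irrationality. The condition
$0<a<1$ is harmless, because $B_{p-2}(a+1)\equiv B_{p-2}(a)-2/a^2\pmod p$ for
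large $p$. Since
\begin{equation}\label{harm}
\sum_{k=1}^{\langle-a\rangle_p}\frac1{k^2}\equiv\frac12B_{p-2}(a)\pmod p,
\end{equation}
this element is, up to a rational factor, the finite analogue of the difference
$\zeta(2,a)-\zeta(2,1-a)$ of Hurwitz zeta values. That real number is
irrational for $N=3,6$ by Calegari, Dimitrov and Tang \cite{CDT}, and for $N=4$
by \cite{OA}. To our knowledge its irrationality is open already for $a=1/5$.
\end{remark}

For even denominators we obtain the following.

\begin{theorem}\label{T2}
Let $a\in(0,1)$ be a rational number with even denominator $N$. Assume that
$N=6$, or that $4\mid N$ and $N\ge12$, or that $N>432$. Then \eqref{main} holds
with $1/(4N)$ replaced by a positive constant depending only on $N$. In
particular, $\cP(a,r)$ has positive lower density for each $r\in\Q$.
\end{theorem}

\begin{remark}
Our results fall short of a complete answer. We leave out $N=4$, $N=8$, and the
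denominators $N\equiv2\pmod4$ with $10\le N\le430$. As
$B_{p-2}(1/4)\equiv8E_{p-3}\pmod p$, the exceptional primes originally
considered in \cite{S} belong to an omitted case. The proof applies whenever
the rational number $W_N$ in \eqref{WN} is positive, and $W_4$, $W_8$ are
negative.
\end{remark}

We now return to super congruences. Let $\ord_p$ denote the $p$-adic valuation,
let $\chi=(\frac{\cdot}{3})$, and let $\omega$ be the Teichm\"uller character.

\begin{theorem}\label{T3}
{\rm (i)} For every $a$ as in Theorem \ref{T1} or Theorem \ref{T2}, the primes
$p$ with
$$\ord_p\bigg(\sum_{k=0}^{p-1}\frac{(a)_k(1-a)_k}{k!^2(2k+1)}
-\frac{1-2a_p}{1-2a}\bigg)=2$$
have positive lower density.

{\rm (ii)} There is a set of primes of lower density greater than $1/8$ on
which the Kubota--Leopoldt value $L_p(2,\chi\omega^{-1})$ is a $p$-adic unit
and
\begin{gather}
\ord_p\bigg(\sum_{k=0}^{p-1}\binom{2k}k-\Big(\frac p3\Big)\bigg)=2,
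\label{c1}\\
\ord_p\bigg(\sum_{k=0}^{p-1}\frac{\binom{2k}k\binom{3k}k}{27^k}
-\Big(\frac p3\Big)\bigg)=2,\label{c2}\\
\ord_p\bigg(\sum_{k=0}^{p-1}(-1)^k(6k+1)\frac{(1/3)_k^3}{k!^3}
-\kappa_pp\bigg)=3,\label{c3}
\end{gather}
where $\kappa_p=1$ if $p\equiv1\pmod3$ and $\kappa_p=-2$ otherwise.
\end{theorem}

\begin{remark}
The lower bounds for the valuations in \eqref{c1}--\eqref{c3} are known super
congruences. The first is due to Sun and Tauraso \cite{ST}. The second was
conjectured by Rodriguez-Villegas and proved by Mortenson \cite{Mo}. The third
is Van Hamme's (E.2) together with its companion for $p\equiv2\pmod 3$; see
Swisher \cite{Sw} and Guo and Wang \cite{GW}. Theorem \ref{T3} shows that none
of the three moduli can be raised, even if a set of primes of density zero is
discarded.
\end{remark}

The usual probabilistic model suggests a much stronger statement, which we
cannot prove for any $a$.

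\begin{conjecture}
For every rational $a\in(0,1)$ other than $1/2$ and every $r\in\Q$, the set
$\cP(a,r)$ has density one.
\end{conjecture}

Our plan is to build from harmonic sums a nonzero determinant which would be
divisible by too many primes if $\cP(a,r)$ were small. This strategy comes from
the recent work cited above, and our matrix was suggested by the one in
\cite{O}, to which it is related when $a=1/3$. Determinants have also been used
in a similar way for congruence preserving sequences \cite{D}. The new point is
a single construction for all $a$, in which the primes of many residue classes
modulo $N$ work against us. An identity between averages shows that for odd $N$
the other classes always outweigh them.

Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 2, 3 and 4.

\section{Proof of Theorem \ref{T1}}

Fix a rational number $a\in(0,1)$ with denominator $N\ge3$. The parity of $N$
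plays no role before Lemma \ref{Lodd}. Let $r=b/c$ be as in Section 1, and let
$n$ be a large integer. All error terms may depend on $a$, but they are uniform
in $r$.

Put
$$\phi(x)=\frac1{x+a}-\frac1{x+1/2},$$
and define rational numbers $f_i$, $g_i$ for $i\in\Z$ by
\begin{equation}\label{fg}
f_0=0,\quad g_0=\frac r2,\quad f_{i+1}-f_i=\phi(i),\quad
g_{i+1}-g_i=\phi'(i).
\end{equation}
Let $I=\{-n,\dots,n\}$, and let $G=(G_{ij})_{i,j\in I}$ be the symmetric
(Loewner) matrix
$$G_{ii}=g_i,\qquad G_{ij}=\frac{f_i-f_j}{i-j}\quad(i\ne j).$$

\begin{lemma}\label{Lrank}
The rank of $G$ is at least $2n-3$.
\end{lemma}

\begin{proof}
Suppose that the kernel has dimension at least $5$. Then it contains a nonzero
vector $(y_j)$ with
$$\sum_jy_j=\sum_jjy_j=\sum_jy_jf_j=\sum_jjy_jf_j=0.$$
Let $\Pi(x)=\prod_{j\in I}(x-j)$ and
$$Q(x)=\Pi(x)\sum_{j\in I}\frac{y_j}{x-j},\qquad
P(x)=\Pi(x)\sum_{j\in I}\frac{y_jf_j}{x-j}.$$
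These are polynomials of degree at most $2n-2$, and $Q\ne0$. For $i\in I$, the
function
$$\frac{P(x)-(f_i+g_i(x-i))Q(x)}{\Pi(x)}
=\sum_{j\ne i}y_j\frac{f_j-f_i}{x-j}-g_i\sum_{j}y_j\frac{x-i}{x-j}$$
is regular at $x=i$, with value $-\sum_jG_{ij}y_j=0$. Hence
$$P(i+z)\equiv(f_i+g_iz)Q(i+z)\pmod{z^2}.$$
By \eqref{fg}, the polynomial
$$(x+a)\Big(x+\frac12\Big)
\big(P(x+1)Q(x)-P(x)Q(x+1)-\phi(x)Q(x)Q(x+1)\big)$$
therefore vanishes to order at least two at each of the $2n$ points
$-n,\dots,n-1$. Its degree is at most $4n-2$, so it is zero. Thus $Y=P/Q$
satisfies $Y(x+1)-Y(x)=\phi(x)$. The residues of the left side at the points of
$-a+\Z$ add up to $0$. Those of the right side add up to $1$, because
$a\ne1/2$. This is a contradiction.
\end{proof}

\begin{remark}
The principle that a very good rational approximation inherits a functional
equation is also used in \cite[Section 5]{FLSZ}.
\end{remark}

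A symmetric matrix has a nonzero principal minor whose order equals its rank.
So we may fix a \emph{nonzero} principal minor $D$ of $cG$ of order at least
$2n-3$.

Let
$$\Theta_N=\{m/N:\ 0<m<N/2,\ \gcd(m,N)=1\}.$$
For a prime $p\nmid6N$ put $\theta_p=\min\{a_p,1-a_p\}\in\Theta_N$. For
$\theta\in(0,1/2)$ we always write $\ve=1/2-\theta$. With $y_+=\max\{y,0\}$,
define two continuous functions of $t\ge0$ by
$$d_\theta(t)=\begin{cases}
2&\text{if }t\le1,\\
4-(2-\ve)t-\min\{\ve t,\,1-t/2\}&\text{if }1\le t\le2,\\
(1-\theta t)_+&\text{if }t\ge2,
\end{cases}$$
and
$$h_\theta(t)=\begin{cases}
((2-\ve)t-2)_+&\text{if }t\le2,\\
(2-\ve t)_+&\text{if }t\ge2.
\end{cases}$$

\begin{lemma}\label{Lp}
Let $p>\sqrt{N(n+1)}$ be a prime and let $\theta=\theta_p$. Then
\begin{equation}\label{v1}
\ord_pD\ge-2n\,d_\theta(p/n)-O(1).
\end{equation}
If $p\notin\cP(a,r)$, then
\begin{equation}\label{v2}
\ord_pD\ge n\,h_\theta(p/n)-2n\,d_\theta(p/n)-O(1).
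\end{equation}
\end{lemma}

\begin{proof}
As $n$ is large, we have $p>6N$. Replacing $(a,r)$ by $(1-a,-r)$ changes $f_i$
into $f_{-i}$, $g_i$ into $-g_{-i}$, and $G_{ij}$ into $-G_{-i,-j}$. It also
changes $a_p$ into $1-a_p$, and it preserves $\cP(a,r)$ since
$B_{p-2}(1-x)=-B_{p-2}(x)$. So we may assume that $a_p=\theta$.

For $j\in I$, the numerators of $j+a$ and $j+1/2$ are less than $p^2$ in
absolute value, and so are the differences of elements of $I$. Hence
\begin{equation}\label{triv}
\ord_pf_i\ge-1\quad\text{and}\quad\ord_p(cG_{ij})\ge-2\qquad(i,j\in I).
\end{equation}
This proves both assertions when $p\le n$. From now on let $p>n$.

Put $\alpha=\langle-a\rangle_p$ and $\beta=(p-1)/2$, so that
$\alpha+a=\theta p$ and $\alpha<\beta$. Let
$$A=I\cap[-\beta,\alpha]\qquad\text{and}\qquad J=\{\alpha+1,\dots,\beta\}.$$
Note that $|J|=\ve p+O(1)$. Among the integers $j$ with $-\beta\le j<\beta$,
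the numbers $\phi(j)$ and $\phi'(j)$ are $p$-integral except at $j=\alpha$.
Therefore
\begin{equation}\label{polar}
\begin{aligned}
f_i,\ cg_i&\in\Z_p&&\text{for }i\in A,\\
f_i-\frac1{\theta p},\ \ c\Big(g_i+\frac1{(\theta p)^2}\Big)&\in\Z_p
&&\text{for }i\in I\cap J.
\end{aligned}
\end{equation}

Let $R$ consist of those $i\in A$ which are congruent modulo $p$ to no other
element of $I$. Set $w_i=1$ for $i\in R$ and $w_i=\theta p$ for
$i\in I\setminus R$, and let $\widetilde G=(w_iw_jG_{ij})$. If $i\in R$ and
$j\ne i$, then $p\nmid i-j$. So $\ord_pG_{ij}\ge-1$, and $\ord_pG_{ij}\ge0$
when $j\in A$. Together with \eqref{triv} and \eqref{polar}, this shows that
$c\widetilde G$ has $p$-integral entries. If its reduction modulo $p$ has
corank $\delta$, then the principal submatrix corresponding to $D$ has corank
at least $\delta-4$ modulo $p$. Since $\theta$ is a $p$-adic unit, it follows
that
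\begin{equation}\label{vD}
\ord_pD\ge\delta-4-2|I\setminus R|.
\end{equation}

Let us count $I\setminus R$. If $p>2n$, then $I\subseteq[-\beta,\beta]$, so
$R=A$ and $|I\setminus R|=(n-\alpha)_+$. Now let $n<p<2n$. Then $A\cup J$ is a
complete system of residues contained in $I$, we have $|A|=(1-\ve)p+O(1)$, and
each residue class contains at most two elements of $I$. The set
$$T=I\setminus(A\cup J)$$
has $2n+1-p$ elements. Exactly $\min\{|J|,n-\beta\}$ of them are congruent to
elements of $J$, and the others correspond bijectively to the elements of
$A\setminus R$. So
$$|I\setminus R|=(2n+1-|A|)+(2n+1-p)-\min\{|J|,n-\beta\}.$$
In both cases $|I\setminus R|=n\,d_\theta(p/n)+O(1)$, and \eqref{v1} follows
from \eqref{vD}.

Suppose now that $p\notin\cP(a,r)$. Then $p\nmid c$ and
$r\equiv B_{p-2}(a)\pmod p$. It remains to show that
$\delta\ge n\,h_\theta(p/n)-O(1)$. Consider
$$\Phi(x)=\sum_{s\in J}\frac1{x-s},\qquad\text{which satisfies}\quad
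\Phi(x+1)-\Phi(x)=\frac1{x-\alpha}-\frac1{x-\beta}.$$
The polynomial $B_{p-2}(x)$ has $p$-integral coefficients and vanishes at
$1/2$. Also $\alpha\equiv-a$ and $\beta\equiv-1/2\pmod p$. Hence
$$\Phi'(0)\equiv-\sum_{s\in J}s^{p-3}
=\frac{B_{p-2}(\alpha+1)-B_{p-2}(\beta+1)}{p-2}
\equiv\frac{B_{p-2}(a)}2\equiv g_0\pmod p.$$
Comparing with \eqref{fg}, we get by induction
$$f_i\equiv\Phi(i)-\Phi(0)\quad\text{and}\quad g_i\equiv\Phi'(i)\pmod p
\qquad(i\in A).$$
Define vectors $u_i\in\mathbb F_p^{J}$ as follows. For $i\in R$ let
$u_i(s)=1/(i-s)$, and for $i\in I\cap J$ let $u_i$ be the unit vector at $s=i$.
We claim that
\begin{equation}\label{gram}
\widetilde G_{ij}\equiv-\sum_{s\in J}u_i(s)u_j(s)\pmod p
\qquad\text{for }i,j\in R\cup(I\cap J).
\end{equation}
For $i,j\in R$, the right side is $(\Phi(i)-\Phi(j))/(i-j)$ if $i\ne j$, and
$\Phi'(i)$ if $i=j$, as required. For $i\in I\cap J$ we use \eqref{polar}. It
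shows that $\widetilde G_{ij}$ is congruent to $1/(i-j)$ if $j\in R$, to $-1$
if $j=i$, and to $0$ if $j$ is another element of $I\cap J$. This proves
\eqref{gram}.

If $p>2n$, then \eqref{gram} describes the whole matrix. Its rank modulo $p$ is
thus at most $|J|$, and $\delta\ge2n-\ve p-O(1)$.

Finally let $n<p<2n$, and denote by $\rho_i$ the rows of $\widetilde G$ modulo
$p$. For $i\in R$ replace $\rho_i$ by
$$\rho_i'=\rho_i-\sum_{s\in J}u_i(s)\rho_s,$$
which does not change the rank. By \eqref{gram}, $\rho_i'$ vanishes in the
columns indexed by $R\cup J$. Next let $j\in A\setminus R$. Distinct elements
of $A\cup J$ are incongruent modulo $p$, so $\ord_pG_{ij}\ge0$ for $i\in A$ and
$\ord_pG_{ij}\ge-1$ for $i\in J$. Thus $\widetilde G_{ij}\equiv0\pmod p$ for
all $i\in A\cup J$. By symmetry of $\widetilde G$, the $|A|$ rows
$$\rho_i'\ \ (i\in R)\qquad\text{and}\qquad\rho_j\ \ (j\in A\setminus R)$$
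are all supported on the columns indexed by $T$. Therefore
$$\delta\ge|A|-|T|=(2-\ve)p-2n-O(1).$$
As $\delta\ge0$ in any case, we obtain \eqref{v2}.
\end{proof}

Write $\langle F(\theta)\rangle_N$ for the arithmetic mean of $F$ over
$\Theta_N$, and set
\begin{equation}\label{WN}
W_N=\Big\langle\frac2\ve+\frac2{2-\ve}-\frac1\theta-\frac1{1-\theta}-6
\Big\rangle_N .
\end{equation}

\begin{lemma}\label{Lglobal}
As $n\to\infty$, we have
\begin{equation}\label{key}
\sum_{p\in\cP(a,r)}h_{\theta_p}(p/n)\log p\ \ge\
W_Nn-\Big(2+\frac1n\Big)\log H(r)-o(n).
\end{equation}
Consequently, as $x\to\infty$,
\begin{equation}\label{key2}
\sum_{\substack{p\le x\\ p\in\cP(a,r)}}\log p\ \ge\
\frac{W_N}{8N}\,x-\log H(r)-o(x).
\end{equation}
\end{lemma}

\begin{proof}
The numbers $\phi(j)$ with $j\in\Z$ are bounded, and $\sum_j|\phi'(j)|$
converges. So the entries of $cG$ are $O(H(r))$. Since $D\ne0$, we get
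\begin{equation}\label{arch}
\sum_p\ord_pD\cdot\log p=\log|D|\le(2n+1)\log H(r)+O(n\log n).
\end{equation}
For any prime $p$, each entry of $cG$ has valuation at least
$-2\log(N(n+1))/\log p$. Hence the primes $p\le\sqrt{N(n+1)}$ contribute at
least $-O(n^{3/2}\log n)$ to the left side of \eqref{arch}. For $p>4Nn$ all
entries are $p$-integral. Moreover, if $\theta\in\Theta_N$, then $d_\theta(t)$
and $h_\theta(t)$ vanish for $t\ge4N$, because $\theta\ge1/N$ and
$\ve\ge1/(2N)$. Applying Lemma \ref{Lp} to the remaining primes, we find that
\begin{equation}\label{lower}
\frac{\log|D|}n\ge\sum_{p\nmid6N}(h_{\theta_p}-2d_{\theta_p})(p/n)\log p
-\sum_{p\in\cP(a,r)}h_{\theta_p}(p/n)\log p-o(n).
\end{equation}

We have $\theta_p=m/N$ exactly when $mp\equiv\pm Na\pmod N$. By the prime
number theorem for arithmetic progressions, the first sum in \eqref{lower} is
therefore
$$n\Big\langle\int_0^\infty(h_\theta(t)-2d_\theta(t))\,dt\Big\rangle_N+o(n).$$
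The graph of $h_\theta$ is a triangle of height $2(1-\ve)$ over the interval
$[2/(2-\ve),2/\ve]$, so
\begin{equation}\label{inth}
\int_0^\infty h_\theta(t)\,dt=\frac{4(1-\ve)^2}{\ve(2-\ve)}
=\frac2\ve+\frac2{2-\ve}-4.
\end{equation}
The two terms in $\min\{\ve t,1-t/2\}$ are equal at $t=1/(1-\theta)$, and this
minimum has integral $\ve/(1-\theta)-\ve/2$ over $[1,2]$. It follows that the
integrals of $d_\theta$ over $[0,1]$, $[1,2]$ and $[2,\infty)$ are
$$2,\qquad2\ve+\frac1{2(1-\theta)}\qquad\text{and}\qquad
\frac1{2\theta}-2+2\theta .$$
Hence
$$2\int_0^\infty d_\theta(t)\,dt=2+\frac1\theta+\frac1{1-\theta}.$$
So the first sum in \eqref{lower} is $W_Nn+o(n)$, and \eqref{key} follows from
\eqref{arch}. To deduce \eqref{key2}, take $n=\lfloor x/(4N)\rfloor$, divide
\eqref{key} by $2+1/n$, and use $0\le h_\theta\le2$.
\end{proof}

The expression averaged in \eqref{WN} is negative for $\theta\le1/4$, and it
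tends to $-\infty$ as $\theta\to0$. Nevertheless we have the following lemma.

\begin{lemma}\label{Lodd}
If $N$ is odd, then $W_N>2\sqrt3-1$.
\end{lemma}

\begin{proof}
Let $m$ run over the integers prime to $N$ with $0<m<N/2$. Each integer in
$(0,N)$ prime to $N$ occurs once among the numbers $m$, $N-m$. As $N$ is odd,
it also occurs once among the numbers $2m$, $N-2m$. Thus
$$\sum_m\Big(\frac1{2m}+\frac1{N-2m}\Big)=\sum_m\Big(\frac1m+\frac1{N-m}\Big).$$
For $\theta=m/N$ we have $1/\ve=2N/(N-2m)$. So multiplication by $2N$ gives
$$\Big\langle\frac1\ve\Big\rangle_N
=\Big\langle\frac1\theta+\frac2{1-\theta}\Big\rangle_N .$$
Using $2/(2-\ve)>1$ and the Cauchy--Schwarz inequality, we conclude that
\[W_N>\Big\langle\frac1\theta+\frac3{1-\theta}\Big\rangle_N-5
\ge(1+\sqrt3)^2-5=2\sqrt3-1.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{Lodd} we have $W_N>2$, so \eqref{key2} implies \eqref{main}. For
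fixed $r$, there are then at least $(x/(4N)-\log H(r))/\log x$ primes $p\le x$
in $\cP(a,r)$. This gives the lower density $1/(4N)$.

Now let $N=3$ and fix $r$. Here $\theta=1/3$, $\ve=1/6$ and $W_3=57/22$. The
function $h=h_{1/3}$ is at most $5/3$ and vanishes for $t\ge12$. Taking
$n=\lfloor x/12\rfloor$ in \eqref{key}, we obtain the lower density
$$\frac{57}{22}\cdot\frac35\cdot\frac1{12}=\frac{57}{440}.$$
Finally, divide \eqref{key} by $n^2$ and sum over the large integers
$n\le x/12$. Only primes $p\le x$ contribute, and by \eqref{inth}
$$\sum_{n\ge1}\frac{h(p/n)}{n^2}\sim\frac1p\int_0^\infty h(t)\,dt
=\frac{100}{11p}\qquad(p\to\infty).$$
Hence the left side of \eqref{logdens} is at least
$\frac{57}{22}\cdot\frac{11}{100}=\frac{57}{200}$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

For an integer $N\ge3$ put
$$\lambda(N)=\log N+\sum_{\ell\mid N}\frac{\log\ell}{\ell-1},$$
where $\ell$ runs over the prime divisors of $N$.

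\begin{lemma}\label{Lpsi}
We have
$$2\lambda(N)+1\le\Big\langle\frac1\theta+\frac1{1-\theta}\Big\rangle_N
\le2\lambda(N)+4-4\log2.$$
\end{lemma}

\begin{proof}
The middle term is twice the mean of $1/x$ over the reduced fractions
$x\in(0,1)$ with denominator $N$. Let $\psi=\Gamma'/\Gamma$, so that
$1/x=\psi(1+x)-\psi(x)$. Gauss's multiplication formula gives
$\sum_{m=1}^q\psi(m/q)=-q(\gamma+\log q)$ for every positive integer $q$. By
M\"obius inversion, the mean of $-\psi(x)$ is $\gamma+\lambda(N)$. The mean of
$x$ is $1/2$, and $\psi$ is concave. So the mean of $\psi(1+x)$ lies between
\[\frac{\psi(1)+\psi(2)}2=\frac12-\gamma\qquad\text{and}\qquad
\psi\Big(\frac32\Big)=2-\gamma-2\log2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The duplication formula $B_k(2x)=2^{k-1}(B_k(x)+B_k(x+1/2))$, with $k=p-2$ and
$x=1/6$, yields
\begin{equation}\label{six}
B_{p-2}\Big(\frac16\Big)\equiv5B_{p-2}\Big(\frac13\Big)\pmod p.
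\end{equation}
As $B_{p-2}(5/6)=-B_{p-2}(1/6)$, the case $N=6$ follows from Theorem \ref{T1}.
In the other cases it suffices, by \eqref{key2}, to show that $W_N>0$. Since
$2/(2-\ve)\ge1+\ve/2$, we have
\begin{equation}\label{Wlow}
W_N\ge\Big\langle\frac2\ve+\frac\ve2\Big\rangle_N
-\Big\langle\frac1\theta+\frac1{1-\theta}\Big\rangle_N-5.
\end{equation}

Suppose that $4\mid N$. The map $\theta\mapsto\ve$ permutes $\Theta_N$, so
$\langle1/\ve\rangle_N=\langle1/\theta\rangle_N$ and
$\langle\ve\rangle_N=\langle\theta\rangle_N=1/4$. Also
$1/(1-\theta)\le1+2\theta$ for $0\le\theta\le1/2$. By \eqref{Wlow} and Lemma
\ref{Lpsi},
$$W_N\ge\Big\langle\frac1\theta+\frac1{1-\theta}\Big\rangle_N
-\Big\langle\frac2{1-\theta}\Big\rangle_N-\frac{39}8
\ge2\lambda(N)-\frac{55}8 .$$
For $N\ge16$ we have $\lambda(N)\ge\log(2N)\ge\log32$, and
$\lambda(12)=\log(24\sqrt3)>\log32$. As $2\log32>6.93>55/8$, we get $W_N>0$.

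Suppose next that $N=2M$ with $M$ odd and $M\ge217$. The map
$\theta\mapsto\ve$ is now a bijection from $\Theta_N$ to $\Theta_M$, and
$\lambda(N)=\lambda(M)+2\log2$. For $0<\ve\le1/2$ we have
$$\frac2\ve+\frac\ve2\ge2\Big(\frac1\ve+\frac1{1-\ve}\Big)-\frac{15}4 .$$
Apply the lower bound of Lemma \ref{Lpsi} to $M$ and the upper bound to $N$.
Then \eqref{Wlow} gives
$$W_N\ge\Big(4\lambda(M)+2-\frac{15}4\Big)-(2\lambda(M)+4)-5
=2\lambda(M)-\frac{43}4 .$$
This is positive because $2\log217>10.75$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T3}]
For large $p$, the numbers $a_p$, $1-a_p$ and $1-2a$ are $p$-adic units. By
\eqref{ZH}, the valuation in (i) is then equal to $2$ exactly when
$p\in\cP(a,0)$. So (i) follows from Theorems \ref{T1} and \ref{T2}.

For (ii), take the set $\cP(1/3,0)$, whose lower density exceeds $1/8$ by
Theorem \ref{T1}. Mattarei and Tauraso \cite{MT} (for the first sum below) and
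Z.-H. Sun \cite{SZH} (for the second) proved that
$$\sum_{k=0}^{p-1}\binom{2k}k\equiv
\sum_{k=0}^{p-1}\frac{\binom{2k}k\binom{3k}k}{27^k}
\equiv\Big(\frac p3\Big)-\frac{p^2}3B_{p-2}\Big(\frac13\Big)\pmod{p^3}$$
for every prime $p>3$. This gives \eqref{c1} and \eqref{c2}.

Let $E_k(x)$ be the Euler polynomial of degree $k$. Theorem 1.5 of Guo and Wang
\cite{GW}, with parameter $1/3$, states that for $p>3$
$$\sum_{k=0}^{p-1}(-1)^k(6k+1)\frac{(1/3)_k^3}{k!^3}
\equiv\kappa_pp+\frac{|\kappa_p|^3}9\,p^3E_{p-3}\Big(\frac13\Big)\pmod{p^4}.$$
The identity $kE_{k-1}(x)=2(B_k(x)-2^kB_k(x/2))$ and \eqref{six} show that
$$E_{p-3}\Big(\frac13\Big)\equiv\frac32B_{p-2}\Big(\frac13\Big)\pmod p.$$
Hence \eqref{c3} holds on our set.

Finally, $\chi\omega^{-1}$ is a nontrivial even character of conductor $3p$. So
the values of $L_p(s,\chi\omega^{-1})$ at integers are $p$-integral and
mutually congruent modulo $p$ \cite[Corollary 5.13]{W}. Using the interpolation
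formula \cite[Theorem 5.11]{W} and $B_{p-2,\chi}=2\cdot3^{p-3}B_{p-2}(1/3)$, we
obtain
$$L_p(2,\chi\omega^{-1})\equiv L_p(3-p,\chi\omega^{-1})
\equiv-\frac{B_{p-2,\chi}}{p-2}
\equiv\frac19B_{p-2}\Big(\frac13\Big)\pmod p.$$
Thus $L_p(2,\chi\omega^{-1})$ is a unit for every $p\in\cP(1/3,0)$.
\end{proof}

\end{document}
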